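\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\sm}{\setminus}

\title{Cutsets, strip structures and stable sets in theta-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theta is a subdivision of $K_{2,3}$. We prove that a maximum weight stable set can be found in polynomial time in graphs with no induced theta. This class contains the claw-free graphs, the even-hole-free graphs, and the graphs with no three-path configuration, and its treewidth is unbounded even when the four basic obstructions are excluded. The main tool is a structure theorem: every bramble of a theta-free graph is either hit by a bounded number of neighborhoods or, after the deletion of a set of bounded stability number, split by a line-graph-like decomposition. We combine this with a polynomial-size family of cutsets that contains, for every stable set, enough cutsets meeting that set in a bounded number of vertices.
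\end{abstract}

\maketitle

\section{Introduction}

Graphs in this paper are finite and simple. A {\em theta} consists of two non-adjacent vertices and three paths between them whose interiors are pairwise disjoint and have no edges between them. A graph is {\em theta-free} if none of its induced subgraphs is a theta. In the \textsc{Maximum Weight Stable Set} problem, we are given a graph with rational vertex weights and must find a stable set of largest total weight.

This problem is \textsf{NP}-hard in general but easy in graphs of bounded treewidth, and problems like it are a principal reason for studying the treewidth of hereditary classes. Abrishami, Chudnovsky, Hajebi and Spirkl \cite{VI} bounded the treewidth in two classes defined by forbidden induced subdivisions, once large complete graphs, complete bipartite graphs, subdivided walls and their line graphs are excluded. They did so by decomposing along cutsets into basic graphs, among them line graphs. No such bound holds for theta-free graphs, by the layered wheels of Sintiari and Trotignon \cite{ST}. We show that a decomposition into line-graph-like pieces still exists, and that it still yields the algorithm.

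\begin{theorem}\label{thm:main}
\textsc{Maximum Weight Stable Set} can be solved in polynomial time in theta-free graphs.
\end{theorem}

Many subclasses of theta-free graphs have been treated separately. Polynomial algorithms are known for line graphs, where the problem is weighted matching \cite{Edmonds}, for claw-free graphs \cite{Minty,NT,Sbihi}, for (theta, wheel)-free graphs \cite{RTV}, and for graphs with no $K_{2,3}$ induced minor \cite{DMS}. Quasi-polynomial algorithms were obtained for graphs with no three-path configuration \cite{TI2} and for even-hole-free graphs \cite{TI4}, through polylogarithmic bounds on the tree independence number. Such bounds fail for line graphs, and we are not aware of an earlier quasi-polynomial algorithm for all theta-free graphs.

Unless $\mathsf{P}=\mathsf{NP}$, the theta in Theorem \ref{thm:main} cannot be replaced by the prism, the pyramid, the wheel, or the subdivisions of $K_{2,4}$. Indeed, the problem is hard in subcubic graphs with every edge subdivided twice (see \cite{Poljak}).

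The structural part of the proof gives the following. Strip structures are defined in Section \ref{sec:strips}. They generalize line graphs, and the seam plays the role of the cliques of a line graph.

\begin{theorem}\label{thm:structure}
There is a constant $d$ such that for every theta-free graph $G$ and every bramble $\B$ of $G$, either:
\begin{itemize}
\item there is a set $Y$ with $|Y|\le d$ such that $N[Y]$ meets every member of $\B$; or
\item there is a set $A$ with $\alpha(A)\le d$ and a thin strip structure on $G\sm A$, with seam $T$, such that $A\cup T$ meets every member of $\B$.
\end{itemize}
\end{theorem}

Apart from the theorems of Ramsey and Menger and an algorithm for weighted matching, the only result we use without proof is the three-in-a-tree theorem of Chudnovsky and Seymour \cite{CS}. We borrow several ideas. Combining that theorem with matching is due to Chudnovsky, Pilipczuk, Pilipczuk and Thomass\'e \cite{CPPT}. Replacing an unknown cutset by a known superset that contains few vertices of the solution is the container method of Abrishami, Chudnovsky, Pilipczuk, Rz\k{a}\.zewski and Thomass\'e \cite{containers}. Separators dominated by few vertices were found for subclasses of theta-free graphs in \cite{XV,TI2}. Other sources are credited where they are used.

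Section \ref{sec:cliques} constructs containers for cliques, and Section \ref{sec:strips} constructs cutsets between pairs of vertices. Section \ref{sec:brambles} proves an algorithmic form of Theorem \ref{thm:structure}. Section \ref{sec:decomp} assembles these into a decomposition of the whole graph, and Section \ref{sec:algorithm} deduces Theorem \ref{thm:main}.

\subsection{Definitions}
Throughout, $G$ is a theta-free graph with $n$ vertices. We identify a vertex set with the subgraph it induces. For $X\subseteq V(G)$, the set $N[X]$ consists of $X$ and all vertices with a neighbor in $X$, and $N(X)=N[X]\sm X$. The size of a largest stable subset of $X$ is $\alpha(X)$. Note that $X\subseteq N[Y]$ for some $Y\subseteq X$ with $|Y|\le\alpha(X)$.

Sets $X,Y$ {\em touch} if $N[X]\cap Y\neq\emptyset$, and are {\em anticomplete} otherwise. Connected sets are non-empty, non-adjacent vertices are distinct, and paths in $G$ are induced. A {\em tripod} is an induced subdivision of $K_{1,3}$. Its vertex of degree three is its {\em center}, and deleting the center leaves its three {\em legs}. A {\em minimal separator} of a connected set $C$ is a set $Z\subseteq C$ such that at least two components $D$ of $C\sm Z$ satisfy $Z\subseteq N(D)$; such components are {\em full}. A {\em bramble} is a non-empty family of connected sets that pairwise touch.

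\section{Cliques and containers}\label{sec:cliques}

A theta-free graph may have exponentially many maximal cliques. In this section, we cover them by polynomially many sets of bounded stability number. We begin with three simple lemmas. The first and third use an argument of Wagon \cite{Wagon}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(a)]
\item If $u,v$ are non-adjacent, then no three pairwise anticomplete connected sets all touch both $u$ and $v$. In particular, $\alpha(N(u)\cap N(v))\le2$.
\item A set $X$ with $\alpha(X)\le a$ is covered by at most $a$ cliques and at most $\binom a2$ sets $N(u)\cap N(v)$ with $u,v$ non-adjacent.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), none of the three sets contains $u$ or $v$, and paths from $u$ to $v$ through them would form a theta. For (b), let $S$ be a maximum stable subset of $X$. For $s\in S$, the vertices $x\in X$ with $N[x]\cap S=\{s\}$ form a clique. Every other vertex of $X$ has two neighbors in $S$.
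\end{proof}

\begin{lemma}\label{lem:ramsey}
For all $q,t$ there exists $q'$ with the following property. Let $B_i^j$, for $1\le i\le q'$ and $0\le j\le t$, be connected sets, which are single vertices when $j\ge1$. Suppose that for each $j$, the sets $B_1^j,\dots,B_{q'}^j$ are pairwise anticomplete. Then $q$ of the sets $B_i=\bigcup_jB_i^j$ are pairwise anticomplete.
\end{lemma}
\begin{proof}
If $i<i'$ and $B_i$ touches $B_{i'}$, color $ii'$ by a pair $(j,j')$ such that $B_i^j$ touches $B_{i'}^{j'}$. By Ramsey's theorem, it suffices to exclude five indices all of whose pairs have color $(j,j')$. Here $j\ne j'$, so by reversing the order we may assume $j\ge1$. The vertices $B_i^j$ for the first two indices and the sets $B_i^{j'}$ for the last three contradict Lemma \ref{lem:basic}(a).
\end{proof}

A {\em stable $q$-transversal} of a family $(Y_i)$ is a stable set of $q$ vertices, chosen from sets $Y_i$ with $q$ distinct indices.

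\begin{lemma}\label{lem:transversal}
If $(Y_i)$ has no stable $q$-transversal, then we can discard at most $2q$ indices so that the union $Y$ of the remaining sets satisfies $\alpha(Y)\le q^2$.
\end{lemma}
\begin{proof}
Take a largest stable transversal $S$ and discard its indices. The union of the remaining sets lies in $N[S]$. For $s\in S$, let $A_s$ be the set of vertices $v$ of this union with $N[v]\cap S=\{s\}$. Two non-adjacent vertices of $A_s$ cannot replace $s$ in the transversal, so each lies in just one remaining set, and it is the same set for both. Thus every stable triple in $A_s$ has a well-defined index. Two triples with different indices would be disjoint and complete to each other, contrary to Lemma \ref{lem:basic}(a). Hence discarding at most one more index for each $s$ destroys all these triples. Now $\alpha(Y)\le2|S|+2\binom{|S|}2\le q^2$.
\end{proof}

The next proof adds one vertex at a time, as in Farber's bound on the number of maximal cliques of a $C_4$-free graph \cite{Farber}.

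\begin{theorem}\label{thm:containers}
For every $a$ there is a constant $f(a)$ such that we can compute in polynomial time a family $\K_a$ of sets with stability number at most $f(a)$, such that every set $X$ with $\alpha(X)\le a$ is contained in a member of $\K_a$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:basic}(b), it suffices to treat $a=1$. Let $c=6q'+9$, where $q'$ is given by Lemma \ref{lem:ramsey} for $q=3$ and $t=1$.

First, let $S$ be a set with $\alpha(S)\le2c$, and let $S^*=\{v\in S:\alpha(N(v)\cap S)>c\}$. We claim that $\alpha(S^*)\le2$. Suppose $u_1,u_2,u_3\in S^*$ are pairwise non-adjacent. By Lemma \ref{lem:basic}(a), there are stable sets $J_i\subseteq N(u_i)\cap S$ of size $c-3$, with $J_i$ anticomplete to $u_j$ for $j\ne i$. A maximal matching in $J_1\cup J_2\cup J_3$ has at least $(c-9)/2$ edges, so we may assume that $q'$ of them join $J_1$ to $J_2$. By Lemma \ref{lem:ramsey}, three of these edges are pairwise anticomplete, contrary to Lemma \ref{lem:basic}(a). This proves the claim. Call $S^*$ and the sets $N[v]\cap S$ with $v\in S\sm S^*$ the {\em reductions} of $S$. They have stability number at most $c$, and every clique of $S$ lies in one of them.

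Let $V(G)=\{v_1,\dots,v_n\}$, and start with the family $\{\emptyset\}$. At step $i$, add $v_i$ to every member $X$ with $\alpha(X\cup\{v_i\})\le c$. Then, for every stable set $U$ of size $c$ anticomplete to $v_i$, consider
\[S_U=N(v_i)\cap N(U)\cap\{v_1,\dots,v_{i-1}\}.\]
We have $\alpha(S_U)\le2c$. Add $S'\cup\{v_i\}$ to the family for every reduction $S'$ of $S_U$. Each step adds $O(n^{c+1})$ sets, and all members have stability number at most $c$.

Let $K\subseteq\{v_1,\dots,v_i\}$ be a clique containing $v_i$. By induction, before step $i$ some member $X$ contains $K\sm\{v_i\}$. If $v_i$ is not added to $X$, then $X$ has a maximum stable set $U$ of size $c$ anticomplete to $v_i$, and $K\sm\{v_i\}\subseteq S_U$. In both cases, $K$ lies in a member after step $i$.
\end{proof}

\section{Strip structures and cutsets}\label{sec:strips}

In this section, we recall the three-in-a-tree theorem and use it to separate pairs of vertices. An {\em extended strip decomposition} of an arbitrary graph $G'$ consists of a graph $H$, a partition of $V(G')$ into possibly empty {\em zones} $\eta(x)$, $\eta(xy)$, $\eta(xyz)$, indexed by the vertices, edges and triangles of $H$, and subsets $\eta(xy,x),\eta(xy,y)\subseteq\eta(xy)$. We call the sets $\eta(xy,x)$ the {\em parts at $x$}, and denote their union by $W_x$. We require that distinct parts at $x$ are complete to each other, and that every other edge between distinct zones joins either
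\begin{itemize}
\item $\eta(x)$ to $W_x$, for a vertex $x$; or
\item $\eta(xyz)$ to $\eta(xy,x)\cap\eta(xy,y)$, for a triangle $xyz$.
\end{itemize}
By adding edges with empty zones, we assume that $H$ has no isolated vertex. A vertex $v$ is {\em peripheral} if $W_x=\{v\}$ for some $x$. We use the following theorem in the form stated in \cite{Majewski}.

\begin{theorem}[\cite{CS}]\label{thm:3tree}
Given a graph $G'$ and $J\subseteq V(G')$ with $|J|\ge2$, we can find in polynomial time either an induced tree containing at least three vertices of $J$, or an extended strip decomposition of $G'$ in which every vertex of $J$ is peripheral.
\end{theorem}

A {\em strip structure} is an extended strip decomposition together with a chosen edge $e_x$ at each $x\in V(H)$. Let $T_x=W_x\sm\eta(e_x,x)$ and $T_U=\bigcup_{x\in U}T_x$. The {\em seam} is $T=T_{V(H)}$. The structure is {\em thin} if $\alpha(T_x)\le2$ for all $x$. In a theta-free graph, every extended strip decomposition gives a thin strip structure: choose $e_x$ so that $\eta(e_x,x)$ is not a clique if possible, and apply Lemma \ref{lem:basic}(a). We restrict a structure to an induced subgraph by intersecting all its sets with the subgraph.

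A connected set is {\em local} if it meets at most one edge zone. For $e=xy\in E(H)$, let
\[\Pi_e=\eta(x)\cup\eta(y)\cup\eta(xy)\cup\bigcup_z\eta(xyz),\qquad \Omega_e=\Pi_e\cup W_x\cup W_y.\]
Every local set lies in some $\Pi_e$, and $N(\Pi_e)\subseteq W_x\cup W_y$. Since vertex zones and triangle zones are pairwise anticomplete, we also have:
\begin{enumerate}[($*$)]
\item If a walk has its ends in distinct edge zones and has no interior vertex in an edge zone, then its ends lie in distinct parts at some vertex of $H$. In particular, they are adjacent.
\end{enumerate}
The next two lemmas hold for a strip structure on any graph $G'$.

\begin{lemma}\label{lem:zone}
For every $e\in E(H)$ there are $U\subseteq V(H)$ and $F\subseteq E(H)$, with $|U|\le4$ and $|F|\le3$, such that every component of $G'\sm T_U$ that meets $\Omega_e$ is disjoint from $T$ and from $\eta(e')$ for all edges $e'\notin F$. Moreover, every component $C$ of $G'\sm T$ is local, and $N(C)\subseteq T_U$ for some $U$ with $|U|\le4$.
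\end{lemma}
\begin{proof}
Let $e=xy$, let $F=\{e,e_x,e_y\}$, and let $U$ be the set of ends of these edges. Suppose a component of $G'\sm T_U$ meets $\Omega_e$ and some edge zone. Walking in it from $\Omega_e$, the first vertex we see in an edge zone lies in $\eta(e)\cup W_x\cup W_y$, and hence in $\eta(e')$ for some $e'\in F$. By ($*$), the component meets no other edge zone, since it avoids $T_U$. As $\eta(e')\cap T\subseteq T_U$, the first statement follows.

A component $C$ of $G'\sm T$ is local by ($*$), so it lies in some $\Pi_e$. By the first statement, $C$ is a component of $G'\sm T_U$.
\end{proof}

A connected set is {\em anchored} if it contains a peripheral vertex or is not local. The following is a variant of a lemma of \cite{CPPT}.

\begin{lemma}\label{lem:anchored}
No local set touches three pairwise anticomplete anchored sets.
\end{lemma}
\begin{proof}
Say that $Q$ {\em owns} $x\in V(H)$ if $Q$ meets two parts at $x$, or $W_x$ is a single vertex of $Q$. Then $W_x\subseteq N[Q]$. By ($*$), an anchored set owns an end of every edge whose zone it meets. Suppose two anticomplete anchored sets meet $W_x$. They meet the same part $\eta(xz,x)$ and neither owns $x$, so both own $z$, which is impossible. Finally, an anchored set that touches $\Pi_{xy}$ meets $W_x\cup W_y$: either it meets $N(\Pi_{xy})$, or it lies in $\Pi_{xy}$ and contains a peripheral vertex.
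\end{proof}

As with the closures of \cite{VI}, the next proof adds edges that stand for paths of the original graph.

\begin{theorem}\label{thm:pairs}
There is a constant $c_1$ such that we can compute in polynomial time a family $\Z$ of vertex sets with the following property. For every stable set $I$ and all non-adjacent $u,v$, there exists $Z\in\Z$ with $|Z\cap I|\le c_1$ such that $u$ and $v$ lie in different components of $G\sm Z$.
\end{theorem}
\begin{proof}
For all non-adjacent $u,v$, all sets $S$ of at most $16$ vertices, and all $A\in\K_8$, let $M=N[u]\cup N[S]\cup A$, and let $D'$ be the component of $G\sm(M\sm\{v\})$ containing $v$. Put $N(D')$ in $\Z$. This set separates $u$ from $v$.

Now fix $I,u,v$. Let $D$ be the component of $G\sm N[u]$ containing $v$, and let $J=I\cap N(D)$. If $|J|\le1$, take $S=\emptyset$ and any $A$. Otherwise, obtain $G^+$ from $D\cup J$ by making $N(s)\cap D$ a clique for every $s\in J$.

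Suppose an induced tree of $G^+$ contains three vertices of $J$. The neighborhoods in $G^+$ of vertices of $J$ are cliques, so $G^+$ has a tripod $Q$ with its leaves in $J$ and its other vertices in $D$. Follow each leg from the center. If we reach an edge $pp'$ that is not in $G$, choose $s\in J$ adjacent to both ends, and replace the part of the leg after $p$ by $s$. Since $Q$ has no triangle, $N[s]\cap Q=\{p,p'\}$. We thus obtain a tripod of $G$ with its leaves in $J$ and its other vertices in $D$. With $u$ it forms a theta, a contradiction.

By Theorem \ref{thm:3tree}, $G^+$ has an extended strip decomposition in which all vertices of $J$ are peripheral. Choose $e_x$ so that its part at $x$ is not a clique of $G^+$, if possible. For each $x$, either $T_x$ is a clique of $G$, or there are $p,p'$, non-adjacent in $G$, such that every vertex of $T_x$ is equal or adjacent in $G^+$ to each of them. In the second case, let $S_x=J\cap N[\{p,p'\}]$. Then $|S_x|\le4$ by Lemma \ref{lem:basic}(a), and $T_x\subseteq(N(p)\cap N(p'))\cup N[S_x]$, with neighborhoods taken in $G$.

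Apply Lemma \ref{lem:zone} to an edge $e$ with $v\in\Pi_e$. By the previous paragraph, we can choose $S\subseteq J$ with $|S|\le16$ and $A\in\K_8$ such that $T_U\subseteq N[S]\cup A$. Every edge zone contains at most two peripheral vertices. Hence the component of $G^+\sm(T_U\sm\{v\})$ containing $v$ has at most six vertices in $J$. Every vertex of $N(D')\cap I$ is one of these or lies in $S\cup A$. So we may take $c_1=22+f(8)$.
\end{proof}

\section{Brambles and strip structures}\label{sec:brambles}

In this section, we prove Theorem \ref{thm:structure}. We first find a strip structure after deleting a few neighborhoods, and then replace these neighborhoods by a set of bounded stability number.

Fix a bramble $\B$ of $G$. For $Z\subseteq V(G)$, the members disjoint from $Z$ all lie in one component of $G\sm Z$. We denote this component by $\beta(Z)$, and put $\beta(Z)=\emptyset$ if there are no such members. We call $Z$ {\em flat} if $\beta(Z)$ has a thin strip structure whose seam meets every member disjoint from $Z$. This includes the case $\beta(Z)=\emptyset$. If $Z$ is flat and $\beta(Z')\subseteq\beta(Z)$, then $Z'$ is flat. When we pass to an induced subgraph, we keep the members contained in it.

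The first lemma is the path argument of Gy\'arf\'as \cite{Gyarfas}.

\begin{lemma}\label{lem:gyarfas}
Let $p_1\in N[\beta(Z)]$. There is a path $p_1,\dots,p_k$ with $p_2,\dots,p_k\in\beta(Z)$ such that, writing $D_i=\beta(Z\cup N[\{p_1,\dots,p_i\}])$, we have $D_k=\emptyset$, and $p_{i+1}$ has a neighbor in $D_i$ for $1\le i<k$.
\end{lemma}
\begin{proof}
Given $p_1,\dots,p_i$, stop if $D_i=\emptyset$. Otherwise $D_i$ is a proper subset of the connected set $D_{i-1}$, and we choose $p_{i+1}\in D_{i-1}\cap N(D_i)$. This vertex is adjacent to $p_i$ and anticomplete to the earlier vertices.
\end{proof}

\begin{lemma}\label{lem:miss}
Let $G'\supseteq\beta(Z)$ be an induced subgraph of $G$ with a thin strip structure. Suppose some member is disjoint from $Z$ and from the seam $T$. Then there is a local set $C$ containing a member, and a set $A$ with $\alpha(A)\le8$, such that $\beta(Z\cup A)\subseteq C$.
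\end{lemma}
\begin{proof}
Let $C$ be the component of $G'\sm T$ containing the member, and let $A=N(C)\cap G'$. By Lemma \ref{lem:zone}, $C$ is local and $\alpha(A)\le8$. If $\beta(Z\cup A)$ is non-empty, it is a connected subset of $G'\sm A$ that touches $C$, so it lies in $C$.
\end{proof}

\begin{lemma}\label{lem:tripod}
Let $Y$ consist of the center of a tripod and its three neighbors in the tripod. Then either $N[Y]$ is flat, or there is a set $A$ with $\alpha(A)\le8$ such that some leg is anticomplete to $\beta(N[Y]\cup A)$.
\end{lemma}
\begin{proof}
Let $Y=\{c,s_1,s_2,s_3\}$, where $c$ is the center. Obtain $G'$ by deleting the vertices of $N[Y]$ that are not on the legs. Each $s_i$ has degree at most one in $G'$, and $c$ has no other neighbor in $G'$. A minimal induced tree of $G'$ containing $s_1,s_2,s_3$ would therefore form a theta with $c$. By Theorem \ref{thm:3tree}, $G'$ has a thin strip structure in which all three legs are anchored. If $N[Y]$ is not flat, apply Lemmas \ref{lem:miss} and \ref{lem:anchored}.
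\end{proof}

The choice of terminals in the next proof comes from the work of Bourneuf, Masa\v{r}\'ikov\'a, Nadara and Pilipczuk \cite{BMNP} on graphs with no long claws. We replace the length of a path by the cost of cutting it off from the bramble.

\begin{lemma}\label{lem:dominated}
There is a set $Y$ with $|Y|\le100$ such that $N[Y]$ is flat.
\end{lemma}
\begin{proof}
Suppose not. Let $r(X)$ be the least size of a set $Y$ such that $X$ is anticomplete to $\beta(N[Y])$. The function $r$ is monotone and subadditive, and is at most one on single vertices. By Lemma \ref{lem:tripod}, every tripod has a leg $L$ with $r(L)\le12$.

Let $P$ be given by Lemma \ref{lem:gyarfas} with $Z=\emptyset$. Every member touches $P$, so $r(P)>100$. Hence $P$ has an initial segment $Q$ consisting of $B_1,M,B_2,v,B_3,u$ in this order, where $u,v$ are vertices and $B_1,B_2,B_3,M$ are paths with $r(B_i)=13$ and $r(M)=51$. Obtain $G'$ by deleting $v$ and $N[B_1\cup B_2\cup B_3]\sm Q$. Let $z_1$ be the first vertex of $B_1$, $z_2$ the last vertex of $B_2$, and $z_3$ the first vertex of $B_3$. In $G'$, the vertices $z_i$ have degree one, and the other vertices of the paths $B_i$ have degree two. So a minimal induced tree of $G'$ containing $z_1,z_2,z_3$ would be a tripod whose legs contain $B_1,B_2,B_3$, which is impossible. Thus $G'$ has a thin strip structure in which $z_1,z_2,z_3$ are peripheral.

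Choose $Y$ with $v\in Y$ and $|Y|\le40$ such that $\beta(N[Y])$ is anticomplete to $B_1\cup B_2\cup B_3$. Then $\beta(N[Y])\subseteq G'$. Since $N[Y]$ is not flat, Lemma \ref{lem:miss} gives a local set $C$ containing a member, and a set $Y'$ with $|Y'|\le48$ and $\beta(N[Y'])\subseteq C$. As $r(M)>50$, at least three vertices of $M$ touch $C$, and two of them are non-adjacent. Hence there are anticomplete subpaths of $B_1\cup M\cup B_2$, starting at $z_1$ and $z_2$, that both touch $C$. The set $B_3\cup\{u\}\cup\beta(N[Q\sm\{u\}])$ is a connected subset of $G'$ anticomplete to both. It contains $z_3$, and it touches $C$ because it contains a member. This contradicts Lemma \ref{lem:anchored}.
\end{proof}

For a flat set $Z$, fix a structure witnessing this, and define
\[\rho_Z(X)=\min\{\alpha(A):X\cap\beta(Z\cup A)=\emptyset\}.\]
We say that such a set $A$ {\em cuts off} $X$. Again $\rho_Z$ is monotone and subadditive, and is at most one on single vertices. We call $\rho_Z(V(G))$ the {\em order} of $Z$. Let $p=12000$.

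\begin{lemma}\label{lem:rank}
Let $Z$ be flat, and write $\rho=\rho_Z$.
\begin{enumerate}[(a)]
\item $\rho(N[L])\le8$ for every local set $L$, and $\rho(W_x)\le8$ for every $x\in V(H)$.
\item Let $s\in N[\beta(Z\cup A)]$ and $\ell\ge1$, and suppose the order of $Z$ exceeds $\alpha(A)+\rho(N[s])+17\ell$. Then there is a path $L$ starting at $s$ with $L\sm\{s\}\subseteq\beta(Z\cup A)$, $\rho(L\sm\{s\})=\ell$, and $\rho(N[L])\le\rho(N[s])+17\ell$.
\item If $\rho(X_i)>p$ for $1\le i\le6$, then $\beta(Z)$ contains pairwise anticomplete paths $L_1,\dots,L_6$ such that $L_i$ starts in $X_i$ and $\rho(L_i)\ge113$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e,U$ be as in Lemma \ref{lem:zone}. If $\beta(Z\cup T_U)$ is non-empty, then it meets the seam, so it avoids $\Omega_e$. This proves (a).

Next, let $P\subseteq\beta(Z)$ be a path cut off by $A'$. Then $P\sm A'$ is anticomplete to $\beta(Z\cup A')$, and $|P\cap A'|\le2\alpha(A')$. By (a), it follows that $\rho(N[P])\le17\rho(P)$. For (b), apply Lemma \ref{lem:gyarfas} to $Z\cup A$ and $s$, obtaining a path $P$. Every member meets $Z\cup A\cup N[P]$, so the order of $Z$ is at most $\alpha(A)+\rho(N[s])+17\rho(P\sm\{s\})$. Thus $\rho(P\sm\{s\})\ge\ell$, and an initial segment of $P$ is as required.

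For (c), choose the paths in turn. At step $i$, some set $A$ with $\alpha(A)\le1929(i-1)$ cuts off the closed neighborhoods of the earlier paths, where $1929=8+17\cdot113$. Apply (b) with $\ell=113$ to a vertex of $X_i\cap\beta(Z\cup A)$.
\end{proof}

\begin{lemma}\label{lem:clique}
If $Z$ is flat, then the vertices $v$ of $G$ with $\rho_Z(N[v])>p$ form a clique.
\end{lemma}
\begin{proof}
Suppose two such vertices $v,v'$ are non-adjacent. By Lemma \ref{lem:rank}, they lie outside $R=\beta(Z)$, and $R$ contains pairwise anticomplete paths $L_1,\dots,L_6$ with $\rho_Z(L_i)\ge113$, the first three starting in $N(v)$ and the last three in $N(v')$. None of them is local. Let $P_i$ be the shortest initial segment of $L_i$ that is not local. By ($*$), its last edge joins two parts at some $x_i\in V(H)$. Then $W_{x_i}\subseteq N[P_i]$, the vertices $x_i$ are distinct, and $\rho_Z(N[P_i])\le16$.

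Let $R'=R\sm\bigcup_i(N(P_i)\sm L_i)$. Let $\Gamma$ be the spanning subgraph of $H$ consisting of the edges $xy$ for which $\eta(xy)\cap R'$ contains a path from $\eta(xy,x)$ to $\eta(xy,y)$. Fix one such path for each edge of $\Gamma$.

Suppose $\Gamma$ has three disjoint paths from $\{x_1,x_2,x_3\}$ to $\{x_4,x_5,x_6\}$. The fixed paths along their edges form three pairwise anticomplete connected sets $Q_1,Q_2,Q_3\subseteq R'$. Each touches one of $P_1,P_2,P_3$ and one of $P_4,P_5,P_6$, and every $P_i$ is touched. If $Q_j$ touches $P_i$, then it contains the unique vertex of $N(P_i)\cap R'$. So each $P_i$ touches only one $Q_j$. Adding to each $Q_j$ the paths it touches, we contradict Lemma \ref{lem:basic}(a).

By Menger's theorem, some set $U$ of at most two vertices meets all such paths of $\Gamma$. For each $x$, at most one $L_i$ meets two parts at $x$. So we may assume that neither $L_1$ nor $L_4$ meets two parts at any vertex of $U$. Some set $A$ with $\alpha(A)\le112$ cuts off all the sets $N[P_i]$ and all $W_x$ with $x\in U$. Then $D=\beta(Z\cup A)$ lies in $R'$ and meets both $L_1$ and $L_4$. Take a walk that starts with the last edge of $P_1$, follows $L_1$ to $D$, continues in $D$ to $L_4$, and follows $L_4$ back through the last edge of $P_4$.

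By ($*$), each change of edge zone along this walk takes place at a vertex of $H$. The first is $x_1$, the last is $x_4$, and by the choice of $L_1,L_4,D$ none is in $U$. If successive changes take place at distinct vertices $x,y$, then between them the walk goes from $\eta(xy,x)$ to $\eta(xy,y)$ and meets no other edge zone. A shortest subwalk between these two parts lies in $\eta(xy)$, because every excursion from $\eta(xy)$ begins and ends in a common part. So $xy\in E(\Gamma)$. Hence $\Gamma\sm U$ has a walk from $x_1$ to $x_4$, a contradiction.
\end{proof}

The next lemma says that if there are four anticomplete choices of vertices whose neighborhoods can be deleted to obtain a flat set, then none of them is needed.

\begin{lemma}\label{lem:uncross}
Let $Y_1,\dots,Y_4$ be pairwise anticomplete sets of at most three vertices. Suppose $Z_i=Z\cup N[Y_i]\cup A_i$ is flat and $\alpha(A_i)\le b$ for each $i$. Then there are $i\ne j$ and a set $A$ with $\alpha(A)\le2b+6p+18$ such that either $Z\cup A$ is flat or $\beta(Z\cup A\cup N[Y_i\cup Y_j])=\emptyset$.
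\end{lemma}
\begin{proof}
For each $i$, the clique given by Lemma \ref{lem:clique} for $Z_i$ meets at most one $Y_j$. Since there are six pairs, some $i\ne j$ satisfy $\rho_{Z_i}(N[Y_j])\le3p$ and $\rho_{Z_j}(N[Y_i])\le3p$. Let $A$ be the union of two sets witnessing these bounds, $A_i$, $A_j$, and $N[Y_i]\cap N[Y_j]$. The last set has stability number at most $18$.

Suppose $D=\beta(Z\cup A\cup N[Y_i\cup Y_j])$ is non-empty. A vertex $w\in N(D)\sm(Z\cup A)$ would lie in exactly one of $N[Y_i]$ and $N[Y_j]$, say in $N[Y_j]$. But then $w\in\beta(Z_i\cup A)$, contrary to the choice of $A$. Hence $\beta(Z\cup A)=D\subseteq\beta(Z_i)$, and $Z\cup A$ is flat.
\end{proof}

\begin{lemma}\label{lem:fan}
There is a constant $g$ with the following property. Let $Z$ be flat, let $y$ be a vertex with $N[y]\subseteq Z$, and let $X=\{s\in N(y):\rho_Z(N[s])\le p\}$. Then either:
\begin{itemize}
\item there is a set $A$ with $\alpha(A)\le g$ such that $X\sm A$ is anticomplete to $\beta(Z\cup A)$; or
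\item there are pairwise anticomplete sets $Y_1,\dots,Y_4$ of size three such that each $N[y]\cup N[Y_i]$ is flat.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\ell=3p+9$, $h=2(p+17\ell)$ and $g=2^{12}(h+4)$. We may assume that the order of $Z$ exceeds $12h$, since otherwise the first outcome holds. An {\em $A_0$-arm} is a path $L$ starting at some $s\in X$, with $L\sm\{s\}\subseteq\beta(Z\cup A_0)$ and $\rho_Z(L\sm\{s\})=\ell$. We prove the following by induction on $j$, for $0\le j\le12$.

\medskip\noindent{\em If $X'\subseteq X$ and $\alpha(A_0)\le(12-j)h$, then either there are $j$ pairwise anticomplete $A_0$-arms starting in $X'$, or there is a set $A$ with $\alpha(A)\le(2^j-1)(h+4)$ such that $X'\sm A$ is anticomplete to $\beta(Z\cup A_0\cup A)$.}\medskip

This is trivial for $j=0$, so let $j\ge1$. If the vertices of $X'$ with a neighbor in $\beta(Z\cup A_0)$ form a clique, let $A$ be this clique. Otherwise, let $s,s'$ be two of them that are non-adjacent. By Lemma \ref{lem:rank}(b), there are $A_0$-arms $L,L'$ starting at $s,s'$, and a set $A_1$ with $\alpha(A_1)\le h$ that cuts off $N[L\cup L']$. Let $D=\beta(Z\cup A_0\cup A_1)$.

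The sets $\{y\}$, $L\sm\{s\}$ and $D$ are pairwise anticomplete. So, by Lemma \ref{lem:basic}(a), the vertices of $X'$ with neighbors in both $L\sm\{s\}$ and $D$ form a clique $K$. Define $K'$ in the same way from $L'$. Every vertex of $X'$ with a neighbor in $D$ lies in one of
\[K,\qquad K',\qquad N(s)\cap N(s'),\qquad X'\sm N[L],\qquad X'\sm N[L'].\]
Apply the inductive hypothesis, with $A_0\cup A_1$, to each of the last two sets. If either gives $j-1$ arms, add $L$ or $L'$, respectively. Otherwise let $A$ be the union of the two resulting sets, $A_1$, $K$, $K'$ and $N(s)\cap N(s')$. This completes the induction.

We may therefore assume that there are twelve pairwise anticomplete $\emptyset$-arms. Split them into four triples, and let $Y_i$ be the set of first vertices of the $i$th triple. Each triple forms a tripod with center $y$. Suppose $N[y]\cup N[Y_i]$ is not flat. By Lemma \ref{lem:tripod}, some arm is disjoint from $\beta(N[y]\cup N[Y_i]\cup A)$, where $\alpha(A)\le8$. Since $N[y]\subseteq Z$, this arm is cut off by $A$ together with any set that cuts off $N[Y_i]$. Thus $\ell\le3p+8$, a contradiction.
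\end{proof}

We call $\B$ {\em $d$-wide} if $G$ has an induced subgraph $G_0$ such that for every $Y\subseteq G_0$ with $|Y|\le d$, some member is contained in $G_0\sm N[Y]$. In that case, no set of stability number at most $d$ meets every member.

\begin{lemma}\label{lem:flat}
There are constants $a_0,d_0$ such that if $\B$ is $d_0$-wide, then there is a flat set $A$ with $\alpha(A)\le a_0$.
\end{lemma}
\begin{proof}
Let $b=6p+18$, $a_0=1+\max(3b,\,4+100g)$ and $d_0=101+p(a_0+100)$. Apply Lemma \ref{lem:dominated} in $G_0$, and add $G\sm G_0$ to the resulting flat set. This gives a flat set $Z_0$ of $G$ of order greater than $d_0-100$. Let $K_0$ be its clique from Lemma \ref{lem:clique}. If $Y\subseteq G\sm K_0$ and $|Y|\le a_0+100$, then $\rho_{Z_0}(K_0\cup N[Y])\le d_0-100$, so some member avoids $K_0\cup N[Y]$.

Replace $G$ by $G\sm K_0$. Now $\beta(N[Y])\ne\emptyset$ whenever $|Y|\le a_0+100$, and it suffices to find a flat set of stability number less than $a_0$. In particular, the second outcome of Lemma \ref{lem:uncross} cannot occur in either application below.

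Call $y$ {\em strong} if $N[y]\cup A$ is flat for some $A$ with $\alpha(A)\le b$. If four strong vertices are pairwise non-adjacent, we are done by Lemma \ref{lem:uncross} with $Z=\emptyset$. So the set $S$ of strong vertices has $\alpha(S)\le3$. By Lemma \ref{lem:dominated} applied in $G\sm S$, there is $Y\subseteq G\sm S$ with $|Y|\le100$ such that $Z=S\cup N[Y]$ is flat. Let $K$ be its clique from Lemma \ref{lem:clique}.

Apply Lemma \ref{lem:fan} to $Z$ and each $y\in Y$. The second outcome would make $y$ strong, by Lemma \ref{lem:uncross}. So there is a set $A_y$ with $\alpha(A_y)\le g$ such that $N(y)\sm(K\cup A_y)$ is anticomplete to $\beta(Z\cup A_y)$. Let $A=S\cup K\cup\bigcup_{y\in Y}A_y$. Then $D=\beta(Z\cup A)$ is non-empty and $N(D)\subseteq A$. Hence $\beta(A)=D\subseteq\beta(Z)$, and $A$ is flat.
\end{proof}

Finally, we show that the strip structures can be listed without knowing the bramble. Taking $G_0=G$ in the definition of a wide bramble, the next theorem implies Theorem \ref{thm:structure}.

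\begin{theorem}\label{thm:list}
There are constants $a$ and $d\ge a+8$ such that we can compute in polynomial time a family $\E$ of pairs $(A,\Sigma)$, where $\alpha(A)\le a$ and $\Sigma$ is a thin strip structure on $G\sm A$, with the following property. For every $d$-wide bramble there is $(A,\Sigma)\in\E$ such that every member meets $A$ or the seam of $\Sigma$.
\end{theorem}
\begin{proof}
Let $a_1=f(a_0)+48$, $a=f(a_1)$ and $d=\max(d_0,\,a+8,\,f(a_0)+p)$. Consider every $A_0\in\K_{a_0}$, every component $R$ of $G\sm A_0$, and every three pairwise anticomplete paths $z_i,z_i',z_i''$ in $R$, for $i=1,2,3$. Let $Y$ consist of the six vertices $z_i,z_i'$. Obtain $R'$ from $R$ by deleting the vertices of $N[Y]$ that are not on these paths, and apply Theorem \ref{thm:3tree} to $R'$ and $\{z_1,z_2,z_3\}$.

Whenever this returns a decomposition, make it a thin strip structure $\Sigma'$. For each $A\in\K_{a_1}$, restrict $\Sigma'$ to the union of the components of $G\sm A$ contained in $R'$. Put the rest of $G\sm A$ in a vertex zone of a new component of $H$. Call the result $\Sigma$, and add $(A,\Sigma)$ to $\E$.

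Let $\B$ be $d$-wide. By Lemma \ref{lem:flat}, some $A_0\in\K_{a_0}$ is flat, and its order exceeds $p$. Let $R=\beta(A_0)$, with the structure witnessing flatness. Take three of the paths given by Lemma \ref{lem:rank}(c). Deleting an initial segment that is local or empty from each, we obtain pairwise anticomplete paths $L_1,L_2,L_3$ with $\rho_{A_0}(L_i)\ge105$, whose first edges join distinct edge zones. Let $z_i,z_i',z_i''$ be the first three vertices of $L_i$. Then $L_i\subseteq R'$. A minimal induced tree of $R'$ containing $z_1,z_2,z_3$ would be a tripod whose legs contain the edges $z_iz_i'$. Its center would touch three pairwise anticomplete anchored sets, contrary to Lemma \ref{lem:anchored}. So the algorithm finds a structure $\Sigma'$ on $R'$.

Let $A_1$ cut off $N[Y]$, with $\alpha(A_1)\le48$. Suppose a member avoids $A_0\cup N[Y]$ and the seam of $\Sigma'$. By Lemmas \ref{lem:miss} and \ref{lem:anchored}, some $L_i$ is disjoint from $\beta(A_0\cup N[Y]\cup A_2)$, where $\alpha(A_2)\le8$. Then $A_1\cup A_2$ cuts off $L_i$, so $\rho_{A_0}(L_i)\le56$, a contradiction. Now choose $A\in\K_{a_1}$ containing $A_0\cup A_1$. Since $\beta(A)\subseteq R\sm N[Y]\subseteq R'$, the corresponding pair $(A,\Sigma)$ is as required.
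\end{proof}

\section{Decompositions of theta-free graphs}\label{sec:decomp}

In this section, we apply the cutsets and strip structures recursively. The difficulty is to keep the neighborhood of each piece inside a bounded number of cutsets, however deep the recursion goes. Let $\Z,c_1$ be as in Theorem \ref{thm:pairs}, let $\E,d$ be as in Theorem \ref{thm:list}, and put
\[t=3d^3,\qquad k=4d^2t.\]

Fix a stable set $I$. A set is {\em light} if it is contained in some $Z\in\Z$ with $|Z\cap I|\le c_1$. A {\em cut} of a connected set $C$ is either a subset of $C$ with stability number at most two, or a light minimal separator of $C$. We start with two sources of wide brambles. The first adapts an argument from \cite{XV,TI2}.

\begin{lemma}\label{lem:inside}
Let $C$ be connected and let $\B$ be a bramble of $C$. If no union of at most $d+1$ cuts of $C$ meets every member, then $\B$ is $d$-wide.
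\end{lemma}
\begin{proof}
For a cut $Z$, let $D_Z$ be the component of $C\sm Z$ containing a member. Let $K$ be the set of vertices of $C$ that lie in $Z\cup D_Z$ for every cut $Z$. By Theorem \ref{thm:pairs}, any two non-adjacent vertices of $C$ are separated in $C$ by a light set, and hence by a light minimal separator. So $K$ is a clique.

Let $Y\subseteq C\sm K$ with $|Y|\le d$. For each $y\in Y$, choose a cut $Z_y$ with $y\notin Z_y\cup D_{Z_y}$. Some member avoids $K$ and all the sets $Z_y$. It lies in every $D_{Z_y}$, so it avoids $N[Y]$. Thus we may take $G_0=C\sm K$.
\end{proof}

\begin{lemma}\label{lem:biclique}
Let $(B_i)$ and $(F_j)$ be families, each of at least $t$ pairwise anticomplete connected sets. Suppose every $B_i$ is disjoint from and touches every $F_j$. Then the sets $B_i\cup F_j$ form a $d$-wide bramble.
\end{lemma}
\begin{proof}
Suppose not. Take $s$ sets from each family, initially with $s=t$, and let $G_0$ be their union. Some $Y\subseteq G_0$ with $|Y|\le d$ touches all the chosen sets of one family. So some $y\in Y$ touches $s/d\ge3$ of them, and therefore lies in a set of the other family. Keep $s/d$ sets touched by $y$, and keep $s/d$ sets of the other family not containing $y$.

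Do this three times, so that three sets of each family remain. Two of the three vertices $y$ lie in different sets of the same family. They are non-adjacent and touch the three remaining sets of the other family, contrary to Lemma \ref{lem:basic}(a).
\end{proof}

An {\em $I$-decomposition} of $G$ is a rooted forest whose nodes are connected sets and whose roots are the components of $G$. At each node $C$, one of the following moves specifies a non-empty set $X\subseteq C$, and the children of $C$ are the components of $C\sm X$.
\begin{itemize}
\item A {\em cut move} chooses at most $2d^2$ cuts of $C$, and $X$ is their union.
\item A {\em strip move} chooses $(A,\Sigma)\in\E$, with seam $T$, and $X=C\cap(A\cup T)$.
\end{itemize}
At a node $C$, we assign prices to certain sets. Cliques of $G$, and minimal separators chosen at proper ancestors of $C$, have price one. Other sets with stability number two have price two. The {\em cost} of a set at $C$ is the least total price of a cover of it by priced sets.

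\begin{theorem}\label{thm:decomp}
There is a constant $m$ such that for every stable set $I$, the graph $G$ has an $I$-decomposition in which $N(C)$ has cost at most $m+k$ at every node $C$.
\end{theorem}
\begin{proof}
Let $\varphi(q)=k+2q+q^4$. Let $q_t$ be given by Lemma \ref{lem:ramsey} for $\varphi(2d+1)$ and $t$, and let $q_{j-1}=\varphi(q_j)$ for $j=t,\dots,1$. Put $m=k+4\max(2d^2q_0,\,\varphi(q_0))$.

If $C'$ is a child of $C$, then $N(C')\cap C$ has cost at most $4d^2$ at $C'$. This is clear for a cut move. For a strip move, $C'$ lies in a component $C^*$ of $G\sm(A\cup T)$, and Lemma \ref{lem:zone} gives
\begin{equation}\label{eq:strip}
N(C')\cap C\subseteq N(C^*)\quad\text{and}\quad\alpha(N(C^*))\le d.
\end{equation}
By Lemma \ref{lem:basic}(b), a set of stability number at most $s$ has cost at most $s^2$.

We build the decomposition in phases. A phase starts at a node $C_0$ where $N(C_0)$ has cost at most $m$; this holds at the roots. Call a connected set $F\subseteq C_0$ {\em expensive} if $N(F)\cap N(C_0)$ has cost more than $m-k$ at $C_0$. A connected subset of $C_0$ containing an expensive set is expensive.

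We show that, along every branch, we can reach a node that is not expensive in at most $t-1$ moves. We then make a cut move with a single vertex, and start new phases at the children. A phase has at most $t$ moves along each branch, and these contribute cost at most $k$. So the neighborhoods have cost at most $m+k$ during a phase, and at most $m$ at its end. Let $\nu(C)$ be the maximum number of pairwise anticomplete expensive subsets of $C$.

\medskip\noindent{\em Case 1: $\nu(C_0)<t$.}
It suffices to find, at each expensive node $C$, a move such that $\nu$ is smaller at every child. Suppose some union $Z$ of at most $2d^2$ cuts of $C$ leaves either no expensive component or at least two. Then this cut move works.

Otherwise, $C\sm Z$ has exactly one expensive component $\gamma(Z)$ for each such $Z$. Let $\B$ consist of the sets $\gamma(Z)$, where $Z$ is a union of at most $d^2$ cuts. This is a bramble, because $\gamma(Z\cup Z')\subseteq\gamma(Z)\cap\gamma(Z')$. It is $d$-wide by Lemma \ref{lem:inside}. Make the strip move given for it by Theorem \ref{thm:list}. For each child $C'$, the set $Z=N(C')\cap C$ is a union of at most $d^2$ cuts, by \eqref{eq:strip}. If $C'$ were expensive, it would be the member $\gamma(Z)$. But no child contains a member. So no child is expensive.

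\medskip\noindent{\em Case 2: $C_0$ contains pairwise anticomplete expensive sets $F_1,\dots,F_t$.}
We show that one strip move suffices. Let $Z_1,\dots,Z_r$ be a cheapest cover of $N(C_0)$; then $r\ge(m-k)/2$. We use the following observation.

\medskip\noindent($\dagger$) {\em Let $U$ be a set of at least $\varphi(q)$ indices. For $i\in U$, let $Z_i'\subseteq Z_i$ be such that the cost of $Z_i\sm Z_i'$ is less than the price of $Z_i$. If $F$ is expensive, then the sets $Z_i'\cap N(F)\cap N(C_0)$, for $i\in U$, have a stable $q$-transversal.}\medskip

Indeed, otherwise Lemma \ref{lem:transversal} gives a cover of $N(F)\cap N(C_0)$ of price at most $m-(|U|-2q)+q^4\le m-k$.

Next we find a set $U_0$ of $q_0$ indices, sets $Z_i'$ as in ($\dagger$), and pairwise anticomplete connected sets $D_i$ disjoint from $C_0$, with $Z_i'\subseteq N[D_i]$ for all $i\in U_0$.

Suppose first that at least half of the sets $Z_i$ are minimal separators chosen at proper ancestors. Then $q_0$ of them were chosen at distinct ancestors $C_i$. Let $C_i'$ be the child of $C_i$ containing $C_0$. Let $D_i$ be a full component of $C_i\sm Z_i$ not containing $C_i'$, and put $Z_i'=Z_i$. The set $D_i$ is anticomplete to $C_i'$, and hence to $C_0$ and to the sets $D_j$ coming from lower ancestors.

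Otherwise, at least $\varphi(q_0)$ of the sets $Z_i$ have stability number at most two and are priced accordingly. By ($\dagger$), they have a stable transversal $\{z_i:i\in U_0\}\subseteq N(C_0)$ of size $q_0$. Put $D_i=\{z_i\}$ and $Z_i'=Z_i\cap N[z_i]$. Then $Z_i\sm Z_i'$ is a clique, and is empty if $Z_i$ is a clique, as required.

Apply ($\dagger$) to $F_1,\dots,F_t$ in turn, each time keeping only the indices of the transversal. We obtain $q_t$ indices $i$ and vertices $z_{ij}\in Z_i'\cap N(F_j)\cap N(C_0)$ such that, for each $j$, the vertices $z_{ij}$ are pairwise non-adjacent. By Lemma \ref{lem:ramsey}, there is a set $U$ of $\varphi(2d+1)\ge t$ indices for which the connected sets
\[B_i=D_i\cup\{z_{i1},\dots,z_{it}\}\]
are pairwise anticomplete. By Lemma \ref{lem:biclique}, the sets $B_i\cup F_j$ with $i\in U$ and $j\le t$ form a $d$-wide bramble. Make the strip move $(A,\Sigma)$ given for it by Theorem \ref{thm:list}.

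Suppose a child $C'$ is expensive, and let $C^*$ be as in \eqref{eq:strip}. By ($\dagger$), there are pairwise non-adjacent vertices $z_i'\in Z_i'\cap N(C')$ for $2d+1$ indices $i\in U$. Since $\alpha(N(C^*))\le d$, the set $N(C^*)$ avoids both $z_i'$ and $B_i$ for one of these indices, and it also avoids some $F_j$. The connected set $C'\cup\{z_i'\}\cup B_i\cup F_j$ therefore lies in $C^*$. This is impossible, because every member meets $A$ or the seam of $\Sigma$. So no child is expensive.

In both cases the set $X$ deleted by the move is non-empty, since $\nu$ decreases. This completes the construction.
\end{proof}

\section{Stable sets in theta-free graphs}\label{sec:algorithm}

In this section, we prove Theorem \ref{thm:main}. We first recall the reduction to matching from \cite{CPPT}. The {\em particles} of a strip structure are its vertex zones, its triangle zones, and, for each edge $e=xy$, the sets
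\[\Pi_e,\qquad \Pi_e^x=(\eta(x)\cup\eta(e))\sm W_y,\qquad \Pi_e^y=(\eta(y)\cup\eta(e))\sm W_x,\qquad \Pi_e^0=\eta(e)\sm(W_x\cup W_y).\]
In a thin structure, each particle meets the seam in a set of stability number at most four.

\begin{lemma}[\cite{CPPT}]\label{lem:matching}
Suppose we are given a graph with weights $w$, a strip structure on it, and a stable set $J_\Pi\subseteq\Pi$ for each particle $\Pi$. We can find in polynomial time a stable set $J$ such that $w(J)\ge w(I)$ for every stable set $I$ satisfying $w(I\cap\Pi)\le w(J_\Pi)$ for all $\Pi$.
\end{lemma}
\begin{proof}
Call the vertex zones, the triangle zones and the sets $\Pi_e^0$ {\em basic}. For each $e=xy$, add to $H$ a new vertex $v_e$ adjacent to $x$ and $y$. Selecting the edge $v_ex$ replaces $\eta(x)$ and $\Pi_e^0$ by $\Pi_e^x$, and similarly for $v_ey$. Selecting $e$ replaces $\eta(x)$, $\eta(y)$, $\Pi_e^0$ and all the zones $\eta(xyz)$ by $\Pi_e$. Give each edge a weight equal to the resulting change in $\sum w(J_\Pi)$.

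The edges of a matching replace different basic particles, and the resulting particles are pairwise anticomplete. A stable set meets at most one part at each vertex of $H$, so it is covered by the particles resulting from some matching. Hence we may take the union of the sets $J_\Pi$ over the particles resulting from a maximum weight matching.
\end{proof}

The decomposition in Theorem \ref{thm:decomp} depends on the unknown solution, so the algorithm does not construct it. As in \cite{containers}, it tries all containers, and the decomposition is used only in the analysis.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By deleting vertices and scaling, we may assume that the weights are positive integers. Replace the weight $w(v_i)$ of the $i$th vertex by $2^nw(v_i)+2^{i-1}$. Now there is a unique optimal stable set $I$, and it is also optimal for the original weights.

Compute $\K_2$, $\K_d$, $\Z$ and $\E$. Let $s=m+k+2d^2$, let $\mathcal A$ be the family of unions of at most $s$ members of $\K_2\cup\K_d\cup\Z$, and let $c=s\max(c_1,f(2),f(d))$. A {\em state} is a pair $(A,P)$, where $A\in\mathcal A$ and $P\subseteq A$ is a stable set with $|P|\le c$. There are polynomially many states.

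We maintain a list of stable sets, initially containing only $\emptyset$. For $X\subseteq V(G)$, let $b(X)$ be the heaviest set $J\cap X$ with $J$ on the current list. We perform $n$ rounds. In each round, for each state $(A,P)$ and each component $R$ of $G\sm(A\cup N(P))$, let $J_R$ be the heaviest of the following candidates.
\begin{enumerate}[(i)]
\item The set $b(R)$.
\item For each $(A',\Sigma)\in\E$ with $A'\subseteq A$, the set given by Lemma \ref{lem:matching} for the restriction of $\Sigma$ to $R$, with the following input. Let $T$ be the seam. For a particle $\Pi$, consider each stable set $P'\subseteq\Pi\cap T$, and form the union of $P'$ with the sets $b(D)$, over all components $D$ of $\Pi\sm(T\cup N(P'))$. Let $J_\Pi$ be the heaviest of these unions.
\end{enumerate}
For each state, we add the stable set $P\cup\bigcup_RJ_R$ to the list. At the end, we output the heaviest set on the list. Since $|P'|\le4$ in (ii), the running time is polynomial.

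Take the $I$-decomposition from Theorem \ref{thm:decomp}. We claim that for every node $C$, after $|C|$ rounds some set on the list contains $I\cap C$. We use induction on $|C|$. There is $A\in\mathcal A$ with $|A\cap I|\le c$ that contains $N(C)$ and also contains the cuts chosen at $C$ or, if the move at $C$ is a strip move $(A',\Sigma)$, the set $A'$. Consider the state $(A,P)$ with $P=A\cap I$, in round $|C|$.

Let $R$ be a component of $G\sm(A\cup N(P))$ that meets $C$. Then $R\subseteq C$. Since $N(R)\cap I=\emptyset$, the set $I\cap R$ is the unique optimal stable set of $R$. If the move at $C$ is a cut move, then $R$ lies in a child of $C$, so $b(R)=I\cap R$ by induction. If it is a strip move, take $P'=I\cap\Pi\cap T$ in (ii). Every component $D$ considered there lies in a child of $C$, so $w(b(D))\ge w(I\cap D)$. Hence $w(J_\Pi)\ge w(I\cap\Pi)$ for every particle, and Lemma \ref{lem:matching} gives a stable subset of $R$ of weight at least $w(I\cap R)$. In both cases $J_R=I\cap R$. So the set added for $(A,P)$ contains $I\cap C$, which proves the claim.

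We run the algorithm on each component of $G$ separately, so we may assume that $V(G)$ is the root. By the claim, the output is $I$.
\end{proof}

The degree of the polynomial is a very large absolute constant, because of the use of Ramsey's theorem. We have not tried to reduce it.

\end{document}
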